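\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{cl}[Thm]{Claim}
\theoremstyle{definition}
\newtheorem{assumptions}[Thm]{Assumptions}
\newtheorem{Ex}[Thm]{Example}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\mO}{\mathcal{O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Supp}{Supp}

\title[Bounded families of singular Fano varieties]{Characterizing bounded families of singular Fano varieties by rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

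\begin{document}
\begin{abstract}
Projective space is characterized by a lower bound on the anti-canonical degrees of its curves. We show what an arbitrary positive lower bound implies. The $n$-dimensional klt Fano varieties with $(-K_X)^n\le V$ and $C\cdot(-K_X)\ge\epsilon$ for every rational curve $C$ form a bounded family. No bound on the singularities is assumed. For Fano varieties with arbitrary normal singularities, we also determine the least $m$ such that $|-mK_X|$ is birational. Up to a factor depending only on $n$, it is the reciprocal of the least degree of a covering family of rational curves.
\end{abstract}
\maketitle

\section{Introduction}
All varieties are defined over $\CC$. By a \emph{Fano variety} we mean a normal projective variety $X$ such that $-K_X$ is $\QQ$-Cartier and ample. Its singularities are restricted only when we say so. The \emph{pseudoindex} $\ell(X)$ is the least degree $C\cdot(-K_X)$ of a rational curve $C\subset X$. Projective space has $\ell(\PP^n)=n+1$, and this singles it out.

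\begin{Thm}[\cite{fjlr}]\label{known}
Let $X$ be a log canonical Fano variety of dimension $n$ with $\ell(X)>n$. Then $X\cong\PP^n$.
\end{Thm}

For smooth $X$ this is due to Cho, Miyaoka and Shepherd-Barron \cite{cmsb} and Kebekus \cite{ke}. Assuming that all curves have degree at least $n+1$, Chen and Tseng \cite{ct} allowed isolated LCIQ singularities, and Chen \cite{ch} allowed arbitrary quotient singularities. The form above is a special case of a recent theorem of Fujino, Jovinelly, Lehmann and Riedl.

In these results a lower bound on the degrees of curves replaces a hypothesis on the singularities. They concern only the top of the range of $\ell(X)$. What survives when $n+1$ is replaced by an arbitrary $\epsilon>0$? Every Fano manifold has $\ell(X)\ge1$, so one should ask for boundedness rather than for a list.

Birkar's solution of the Borisov--Alexeev--Borisov conjecture \cite{b21} gives boundedness from a lower bound on log discrepancies. Jiang \cite{ji} obtains it from lower bounds on the volume and the alpha invariant. Both assume control of singularities, those of $X$ or those of its anti-canonical $\QQ$-divisors. Zhuang \cite{zh} proves birational boundedness for arbitrary singularities, when the Seshadri constant of $-K_X$ exceeds $n-1+\epsilon$.

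A lower bound on $\ell(X)$ alone is not enough. For $n\ge2$, the $n$-dimensional cones $\PP(1,\dots,1,d)$ have $\ell=1+n/d$, and their volumes $(n+d)^n/d$ are unbounded. Our main theorem says that the volume is the only obstruction.

\begin{Thm}\label{main}
Fix positive integers $n,p$ and positive real numbers $\epsilon,V$. There is a positive integer $r$ with the following property. Let $(X,B)$ be a projective klt pair of dimension $n$ such that $pB$ is integral and $A=-(K_X+B)$ is ample. Assume that
$$A^n\le V\qquad\text{and}\qquad C\cdot A\ge\epsilon\ \text{ for every rational curve } C\subset X.$$
Then $rA$ is a very ample Cartier divisor. The pair $(X,B)$ is $\frac1r$-lc, and such pairs form a bounded family.
\end{Thm}

Taking $B=0$ gives a numerical criterion for boundedness.

\begin{Cor}\label{criterion}
A set of $n$-dimensional klt Fano varieties is bounded if and only if the volumes $(-K_X)^n$ are bounded above and the pseudoindices $\ell(X)$ are bounded away from zero.
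\end{Cor}

Read contrapositively, this is an existence theorem for rational curves. If the volume stays bounded and the minimal log discrepancy tends to zero, then there are rational curves whose degree tends to zero. This applies, for instance, to the klt $\QQ$-Gorenstein Fano degenerations of $\PP^n$. Bend and break gives only bounds such as $n+1$ or $2n$.

Our second theorem needs no assumption on the singularities or on the volume. Let $\lambda(X)$ be the least degree $C\cdot(-K_X)$ of a rational curve that belongs to a covering family. Thus $\ell(X)\le\lambda(X)$. Write $\sigma(X,x)$ for the Seshadri constant of $-K_X$ at $x$.

\begin{Thm}\label{birational}
There is a constant $c=c(n)$ such that the following hold for every Fano variety $X$ of dimension $n$. Put $\lambda=\lambda(X)$.
\begin{enumerate}
\item The system $|-mK_X|$ is birational for every integer $m\ge c/\lambda$, and for no positive integer $m<1/\lambda$.
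\item For a general point $x\in X$ we have $\lambda/c\le\sigma(X,x)\le\lambda$.
\item Every point of $X$ lies on a rational curve $C$ with
$$C\cdot(-K_X)\le c\,\big((-K_X)^n\big)^{1/n}.$$
\end{enumerate}
\end{Thm}

Birkar \cite[Theorem 1.2]{b19} proved that $|-mK_X|$ is birational for a bounded $m$ when $X$ is $\epsilon$-lc, and this hypothesis cannot simply be dropped. Theorem~\ref{birational} identifies the obstruction in general: it is a covering family of rational curves of small degree. We deduce the theorem from Birkar's work on polarised varieties \cite{b23}.

Here is the strategy for Theorem~\ref{main}. The difficulty is that $A$ is not Cartier and that $X$ may be very singular. We first extract the divisors of small log discrepancy, say by $\pi:Y\to X$. This improves the singularities, but $\pi^*A$ then has coefficients with uncontrolled denominators. We therefore replace it by
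$$N=K_Y+G+m\pi^*A,$$
where $G$ is a small boundary chosen so that $4N$ is integral. The hypothesis on curves makes $N$ nef for a bounded $m$, and then a bounded multiple of $N$ is birational.

The main work is to pass from birational boundedness to boundedness. The criterion \cite[Theorem 1.5]{b23} needs a nef log canonical divisor whose boundary has coefficients bounded away from zero, and we do not have one. Instead we bound from below the log canonical threshold of every effective $\QQ$-divisor in the class of $N$. A complement shows that a valuation violating such a bound is nearly monomial on a bounded model, and Dirichlet approximation then rules it out. The idea of reducing to a toroidal problem by means of complements comes from \cite{b21}. The threshold bound implies that $Y$ is bounded. Finally, the discrepancies of $\pi$ form a nondegenerate solution of one of finitely many polynomial systems, so they take finitely many values.

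Section 2 collects the results that we quote. Theorem~\ref{birational} is proved in Section 3. Section 4 constructs $Y$ and proves the main estimate, Proposition~\ref{threshold}. In Section 5 we finish the proof of Theorem~\ref{main} and discuss some consequences, including one for a conjecture of Fujino and Ishitsuka.

\section{Rational curves, linear systems and complements}
We use the language of \cite{km}, and the results of \cite{bchm} on minimal models. The log discrepancy of a prime divisor $F$ over $Y$ with respect to a sub-pair $(Y,\Delta)$ is written $a(F;Y,\Delta)$. The pair is $\delta$-lc if all of these numbers are at least $\delta$. The fractional part of a divisor $D$ is $\{D\}=D-\lfloor D\rfloor$. Canonical divisors on birational varieties are always chosen compatibly. A linear system is \emph{birational} if it defines a birational map onto its image.

\subsection{Rational curves}
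The cone theorem \cite[Theorem 3.7]{km} provides negative extremal rational curves of length at most $2n$. It has the following immediate consequence.

\begin{Lem}\label{cone}
Let $(Y,\Delta)$ be a projective klt pair of dimension $n$, let $D$ be a nef $\QQ$-divisor, and let $\epsilon>0$. Assume that $D\cdot C\ge\epsilon$ for every rational curve $C$ with $(K_Y+\Delta)\cdot C<0$. Then $K_Y+\Delta+\frac{2n}{\epsilon}D$ is nef.
\end{Lem}

\begin{Thm}[Miyaoka--Mori, {\cite[II.5.8]{ko96}}]\label{mm}
Let $W$ be a smooth projective variety of dimension $n$, $D$ a nef $\QQ$-divisor, and $C$ an irreducible curve with $K_W\cdot C<0$. Through every point of $C$ there is a rational curve $C'$ with
$$D\cdot C'\le 2n\,\frac{D\cdot C}{-K_W\cdot C}.$$
\end{Thm}

\subsection{Four results of Birkar}
\begin{Thm}[{\cite[Theorem 1.1]{b23}}]\label{effbir}
There is $k_0=k_0(n)$ with the following property. Let $Y$ be a projective $\frac12$-lc variety of dimension $n$, and $M$ a nef and big integral divisor with $M-K_Y$ pseudo-effective. Then $|kM|$ is birational for every $k\ge k_0$.
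\end{Thm}

\begin{Thm}[{\cite[Theorem 1.7 and 6.1]{b19}}]\label{complement}
There is $q=q(n)$ such that every $\QQ$-factorial projective variety $Y$ of Fano type and dimension $n$ has a boundary $\Theta$ with $(Y,\Theta)$ lc and $q(K_Y+\Theta)\sim0$.
\end{Thm}

When $-K_Y$ is not nef, one runs a $(-K_Y)$-MMP and pulls back a complement from the resulting model.

\begin{Thm}[{\cite[Proposition 4.4]{b19}}]\label{model}
Fix $n$ and positive numbers $\delta,V'$. Let $Y$ be a $\QQ$-factorial projective variety of dimension $n$, and let $\Delta\ge0$ have all nonzero coefficients at least $\delta$. Let $M\ge0$ be a nef integral divisor such that $|M|$ is birational, $M^n\le V'$, and $M-(K_Y+\Delta)$ is pseudo-effective. Then there are a projective log smooth pair $(Z,\Sigma)$, with $\Sigma$ reduced, and a birational map $Z\dashrightarrow Y$ such that:
\begin{enumerate}
\item $(Z,\Sigma)$ lies in a bounded family depending only on $n,\delta,V'$;
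\item $\Sigma$ contains the exceptional divisors of $Z\dashrightarrow Y$ and the birational transform of $\Supp(\Delta+M)$;
\item the divisor obtained by pulling $M$ back to a common resolution and pushing it down to $Z$ has coefficients bounded in terms of $n,\delta,V'$.
\end{enumerate}
\end{Thm}

The next statement is the birational case of the boundedness of Fano type fibrations.

\begin{Thm}[{\cite[Theorem 1.2]{b24}}]\label{crepant}
Fix $n$ and $\rho$. Let $(Y,\Delta)$ be a projective $\frac12$-lc pair of dimension $n$, and $g:Y\to T$ a birational contraction with $K_Y+\Delta\sim_\QQ g^*L$. Assume that $T$ has a very ample divisor $H_T$ such that $H_T^n\le\rho$ and $H_T-L$ is ample. Then $Y$ lies in a bounded family depending only on $n$ and $\rho$.
\end{Thm}

\subsection{Cartier divisors}
Let $y$ be a closed point of a klt variety $Y$ of dimension $n$. Its normalized volume is
$$\widehat{\vol}(y,Y)=\inf_v\ a_Y(v)^n\vol(v),$$
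where $v$ runs over the real valuations centered at $y$ with finite log discrepancy $a_Y(v)$.

\begin{Thm}[{\cite[Corollary 1.4]{xz}}]\label{index}
Every $\QQ$-Cartier Weil divisor on $Y$ has Cartier index at most $n^n/\widehat{\vol}(y,Y)$ at $y$.
\end{Thm}

\begin{Thm}[{\cite[Theorem 1.1 and Lemma 1.2]{ko93}}]\label{veryample}
Let $(T,\Delta)$ be a projective klt pair of dimension $n$, and $L$ an ample Cartier divisor with $L-(K_T+\Delta)$ ample. Then a multiple of $L$ depending only on $n$ is very ample.
\end{Thm}

\section{Covering families of rational curves}
In this section $X$ is an arbitrary Fano variety of dimension $n$, and $\lambda=\lambda(X)$. Take a log resolution $\phi:W\to X$ and write
$$D=\phi^*(-K_X)=-(K_W+B_W).$$
The divisor $D$ is semiample and big. The divisor $B_W$ is exceptional with simple normal crossing support. Its coefficients are arbitrary rational numbers.

\begin{Lem}\label{pseff}
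We have $\lambda\le2n$, and $K_W+\frac{2n}{\lambda}D$ is pseudo-effective.
\end{Lem}
\begin{proof}
Suppose that $t>0$ and that $K_W+tD$ is not pseudo-effective. By \cite{bdpp}, it is negative on an irreducible curve $C$ through a very general point of $W$. Then $-K_W\cdot C>tD\cdot C\ge0$. Theorem~\ref{mm} gives a rational curve $C'$ through that point with $D\cdot C'<2n/t$. Its image in $X$ belongs to a covering family, so $\lambda<2n/t$.

This applies to every $t<1$, because $\phi_*(K_W+tD)=(1-t)K_X$. Hence $\lambda\le2n$. It cannot apply to $t=2n/\lambda$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{birational}]
Put $j_0=\lceil4n/\lambda\rceil$. Let $j\ge j_0$ be an integer and $t=1+j/2$. Define
$$G=\tfrac12\{2tB_W\},\qquad N=K_W+G+tD.$$
Substituting $D=-K_W-B_W$ gives
$$2N=-jK_W-\lfloor2tB_W\rfloor.$$
Thus $2N$ is integral and $\phi_*(2N)=-jK_X$. Since $t>2n/\lambda$, Lemma~\ref{pseff} shows that $N$ is big.

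The coefficients of $G$ lie in $[0,\frac12)$. So we can choose an effective $D'\sim_\QQ tD$ such that $(W,G+D')$ is $\frac12$-lc. Let $W\dashrightarrow Y$ be a $\QQ$-factorial minimal model of this pair, and denote pushforwards by a subscript $Y$. Then $Y$ is $\frac12$-lc, $2N_Y$ is a nef and big integral divisor, and
$$2N_Y-K_Y\sim_\QQ N_Y+G_Y+D'_Y$$
is big. By Theorem~\ref{effbir}, $|2kN_Y|$ is birational for $k\ge k_0$. The map $W\dashrightarrow Y$ is $N$-negative, so $|2kN|$ is birational as well. Pushing down to $X$, we find that
$$|-kjK_X|\ \text{ is birational whenever } k\ge k_0 \text{ and } j\ge j_0.$$

The set of $m$ for which $|-mK_X|$ is birational is closed under addition. Every integer $m\ge(2k_0+1)j_0+k_0^2$ can be written as $k_0j+(k_0+1)j'$ with $j,j'\ge j_0$. Since $\lambda\le2n$, this includes every $m\ge c_1/\lambda$, where
$$c_1=6n(2k_0+1)+2nk_0^2.$$

Now suppose that $|-mK_X|$ is birational. The associated map is an embedding near a general point $x$. For any curve $C\ni x$, some member of the system passes through $x$ without containing $C$. Hence
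$$C\cdot(-mK_X)\ge\mult_xC,$$
that is, $\sigma(X,x)\ge1/m$. On the other hand, a general point lies on a rational curve of degree at most $\lambda$, so $\sigma(X,x)\le\lambda$. Therefore $m\ge1/\lambda$.

Put $c=c_1+2n$. We have proved (1). Taking $m=\lceil c_1/\lambda\rceil\le c/\lambda$ gives (2). By specialization, every point of $X$ lies on a rational curve of degree at most $\lambda$. So (3) follows from (2) and the inequality $\sigma(X,x)^n\le(-K_X)^n$.
\end{proof}

\section{A model with mild singularities}
Theorem~\ref{birational} uses only curves through a general point. These curves cannot detect boundedness.

\begin{Ex}\label{markov}
Let $a\le b\le c$ be positive integers with $a^2+b^2+c^2=3abc$, and let $X=\PP(a^2,b^2,c^2)$. These surfaces are $\QQ$-Gorenstein degenerations of $\PP^2$ \cite{hp}. They have $K_X^2=9$ and $h^0(-jK_X)=\binom{3j+2}{2}$, and they form an unbounded set.

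The anti-canonical polygon $P$ has $10$ lattice points, while $3P$ has $55$. A line through the origin meets $P$ in a segment of lattice length less than $11$, so it contains at most $34$ lattice points of $3P$. Hence the lattice points of $3P$ are not collinear. It follows that $|-3K_X|$ is birational and $\lambda(X)\ge\frac13$.

The unboundedness is detected by one special curve. The first coordinate line has degree $3a/bc$, which tends to zero.
\end{Ex}

\begin{assumptions}\label{assu}
In the rest of the proof of Theorem~\ref{main}, $(X,B)$ and $A$ satisfy its hypotheses. We fix a multiple $m$ of $p$ with $m\ge1+2n/\epsilon$. A number is called \emph{bounded} if its absolute value is at most a constant depending only on $n,p,\epsilon,V$.
\end{assumptions}

\begin{Lem}\label{construction}
There is a birational morphism $\pi:Y\to X$ from a $\QQ$-factorial projective variety with the following properties. Write
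$$K_Y+B_Y=\pi^*(K_X+B)=-A_Y,\qquad B_Y=\tilde B+\sum_{i=1}^sb_iE_i,$$
where $\tilde B$ is the birational transform of $B$ and the $E_i$ are the exceptional prime divisors. Put
$$G=\tfrac14\{4mB_Y\},\qquad N=K_Y+G+mA_Y.$$
Then:
\begin{enumerate}
\item $\frac12<b_i<1$ for every $i$, and $Y$ is of Fano type;
\item $(Y,G)$ is $\frac12$-lc;
\item $4N$ is integral, $N-A_Y$ is nef, and $N$ is semiample and big;
\item $N^n\le(m-1)^nV$;
\item there is a bounded multiple $k$ of $4$ such that $|kN|$ is birational and $kN-B_Y$ is pseudo-effective. In particular $N^n\ge k^{-n}$.
\end{enumerate}
\end{Lem}
\begin{proof}
Only finitely many exceptional divisors over $X$ have log discrepancy less than $\frac12$ with respect to $(X,B)$. By \cite[Corollary 1.4.3]{bchm}, there is a $\QQ$-factorial model $Y_0\to X$ extracting exactly these divisors. Let $B_0$ be the crepant boundary, and put $G_0=\frac14\{4mB_0\}$.

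Since $mB$ is integral, $G_0$ is supported on the exceptional divisors. Its coefficients are less than $\frac14$, so $G_0\le\frac12B_0$. A divisor $F$ exceptional over $Y_0$ satisfies
$$a(F;Y_0,G_0)\ge a(F;X,B)\ge\tfrac12.$$
Hence $(Y_0,G_0)$ is $\frac12$-lc. Let $Y$ be a minimal model of $(Y_0,G_0)$ over $X$. Then (2) holds. The pair $(Y,B_Y)$ is klt with $-(K_Y+B_Y)$ nef and big, so (1) holds too.

Substituting $A_Y=-K_Y-B_Y$ gives
\begin{equation}\label{twoforms}
N=(1-m)K_Y-\tfrac14\lfloor4mB_Y\rfloor=(m-1)A_Y-(B_Y-G).
\end{equation}
The first expression shows that $4N$ is integral. Let $C\subset Y$ be a rational curve with $(K_Y+G)\cdot C<0$. As $K_Y+G$ is nef over $X$, the image $\pi(C)$ is a rational curve, and so $A_Y\cdot C\ge\epsilon$. By Lemma~\ref{cone}, the divisor $N-A_Y=K_Y+G+(m-1)A_Y$ is nef. Thus $N$ is nef and big, and it is semiample because $Y$ is of Fano type. This proves (3).

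The second expression in \eqref{twoforms} gives $N\le(m-1)A_Y$, and hence (4). It also gives
$$2(m-1)A_Y-B_Y=2N+(B_Y-2G),$$
which is big. Since $N-A_Y$ is nef, $kN-B_Y$ is big for $k\ge2(m-1)$. Finally, $4N-K_Y=3N+G+mA_Y$ is big, so Theorem~\ref{effbir} applies to $4N$. This proves (5).
\end{proof}

We keep this notation, and come to the main estimate.

\begin{Prop}\label{threshold}
There is $t>0$, depending only on $n,p,\epsilon,V$, such that $(Y,tL)$ is lc for every effective $\QQ$-divisor $L\sim_\QQ N$.
\end{Prop}
\begin{proof}
Fix a prime divisor $F$ over $Y$. Put $v=\ord_F$ and $a=a(F;Y,0)$. We must bound $v(L)/a$. The constants $C_1,C_2,\dots$ below are bounded, and in particular independent of $F$ and $L$.

\medskip\noindent
Step 1. A bounded log smooth model.

Let $\Theta$ be given by Theorem~\ref{complement}, and choose $M\in|kN|$. The nonzero coefficients of $\Theta+B_Y$ are at least $\min\{\frac1q,\frac1p,\frac12\}$, and
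$$M-(K_Y+\Theta+B_Y)\sim_\QQ kN-B_Y$$
is pseudo-effective. So Theorem~\ref{model} applies with $\Delta=\Theta+B_Y$. Let $(Z,\Sigma)$ be the resulting pair.

Choose a very ample divisor $H_Z$ on $Z$ such that $\deg\Sigma$ and $\deg K_Z$ are bounded, where $\deg D=D\cdot H_Z^{n-1}$. For $D=\sum d_iD_i$ with distinct prime divisors $D_i$, put
$$\|D\|=\sum|d_i|\deg D_i.$$
Let $\alpha:W\to Y$ and $\gamma:W\to Z$ be a common resolution. For a $\QQ$-divisor $D$ on $Y$, write $D_Z=\gamma_*\alpha^*D$. By Theorem~\ref{model}, $\deg N_Z=\frac1k\deg M_Z$ is bounded. Since $A_Y$ and $N-A_Y$ are nef, we have $0\le\deg(A_Y)_Z\le\deg N_Z$.

As $K_Y+\Theta\sim_\QQ0$, the pair $(Y,\Theta)$ is crepant to a sub-pair on $Z$. The boundary of that sub-pair is supported on $\Sigma$ and has coefficients at most $1$. Therefore
\begin{equation}\label{toroidal}
0\le a(F;Z,\Sigma)\le a(F;Y,\Theta)\le a.
\end{equation}

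\medskip\noindent
Step 2. A sub-pair of bounded degree.

Both $A_Y$ and $N$ are semiample. Choose an effective $A'\sim_\QQ mA_Y$ such that $(Y,G+A')$ is $\frac12$-lc. Choose an effective $N'\sim_\QQ N$ that does not contain the center of $F$ on $Y$. Then
$$K_Y+G+A'-N'\sim_\QQ0.$$
So the sub-pair $(Y,G+A'-N')$ is crepant to a sub-pair $(Z,\Gamma)$. Explicitly,
$$\Gamma=\Gamma_0+A'_Z-N'_Z,\qquad\text{where } K_Z+\Gamma_0=(K_Y+G)_Z.$$

We claim that $\|\Gamma\|$ is bounded. The effective divisors $A'_Z$ and $N'_Z$ have bounded degree by Step 1. Since $\deg\Gamma=-\deg K_Z$, the number $\deg\Gamma_0$ is bounded. Moreover $\Gamma_0$ is supported on $\Sigma$ and has coefficients at most $\frac12$. So its positive part has bounded degree, and then so does its negative part. This proves the claim.

For every prime divisor $F'$ over $Z$ we have
\begin{equation}\label{half}
a(F';Z,\Gamma)=a(F';Y,G+A')+\ord_{F'}(N')\ge\tfrac12.
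\end{equation}
For $F$ itself, the choice of $N'$ gives
\begin{equation}\label{upper}
a(F;Z,\Gamma)=a(F;Y,G+A')\le a.
\end{equation}

\medskip\noindent
Step 3. The weights of $F$ along $\Sigma$.

Let $\Sigma_1,\dots,\Sigma_h$ be the components of $\Sigma$ that contain the center of $F$ on $Z$. Let $S$ be the component of their intersection that contains this center. For $u\in\RR_{\ge0}^h$, let $v_u$ be the monomial valuation at the generic point of $S$ with $v_u(\Sigma_i)=u_i$, and put $|u|=\max u_i$. Set
$$w=(v(\Sigma_1),\dots,v(\Sigma_h)).$$
If $h=0$, then $S=Z$, the valuation $v_w$ is trivial, and $|w|=0$.

\begin{cl}\label{weights}
The ratio $|w|/a$ is bounded.
\end{cl}
\begin{proof}
We may assume $h\ge1$. Consider the function
$$f(u)=u_1+\dots+u_h-v_u(\Gamma).$$
It is homogeneous of degree one. By Lemma~\ref{izumi}(1) below, it is Lipschitz for the maximum norm, with a bounded constant $C_1\ge1$. Let $u$ be a nonzero integer point. Then $v_u=d\cdot\ord_{F'}$ for a prime divisor $F'$ and an integer $d\ge1$, and $f(u)=d\cdot a(F';Z,\Gamma)$. So $f(u)\ge\frac12$ by \eqref{half}.

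Put $Q=\lceil4C_1\rceil^n$. By Dirichlet's theorem on simultaneous approximation, there are an integer $1\le j\le Q$ and a point $u\in\ZZ^h$ with
$$\Big|u_i-j\frac{w_i}{|w|}\Big|\le\frac1{4C_1}\qquad\text{for all } i.$$
The entries of $u$ are nonnegative, and one of them equals $j$. Hence
$$\frac{j}{|w|}f(w)\ge f(u)-\frac14\ge\frac14,\qquad\text{so}\qquad |w|\le4Qf(w).$$

It remains to bound $f(w)$. We have
$$a(F;Z,\Gamma)=a(F;Z,\Sigma)+\sum w_i-v(\Gamma)\ge f(w)-C_2\,a(F;Z,\Sigma)$$
by Lemma~\ref{izumi}(2). Together with \eqref{toroidal} and \eqref{upper}, this gives $f(w)\le(1+C_2)a$.
\end{proof}

\noindent
Step 4. Conclusion.

Let $L\sim_\QQ N$ be effective. Since $L$ is nef, the negativity lemma gives $\alpha^*L\le\gamma^*L_Z$. Also $\|L_Z\|=\deg N_Z$ is bounded. Apply Lemma~\ref{izumi}(2), and then Lemma~\ref{izumi}(1) with $u=w$ and $u'=0$. We obtain
$$v(L)\le v(L_Z)\le v_w(L_Z)+C_3\,a(F;Z,\Sigma)\le C_4|w|+C_3\,a(F;Z,\Sigma).$$
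By Claim~\ref{weights} and \eqref{toroidal}, the right side is at most $C_5a$. Take $t=1/C_5$.
\end{proof}

We still have to prove the lemma used in Steps 3 and 4. The Lipschitz continuity of monomial valuations is studied in \cite{bfj}, and the comparison of $v$ with $v_w$ in \cite{jm}. We need constants that are uniform in the degree, so we give a direct argument.

\begin{Lem}\label{izumi}
Let $(Z,\Sigma)$ be a projective log smooth pair of dimension $n$ with $\Sigma$ reduced. Measure degrees by a very ample divisor $H_Z$, and let $\rho\ge\deg\Sigma$ be a positive integer. Let $v=\ord_F$ for a prime divisor $F$ over $Z$, and define $S$, $v_u$ and $w$ as in Step 3. Then for every $\QQ$-divisor $D$ on $Z$:
\begin{enumerate}
\item $|v_u(D)-v_{u'}(D)|\le\rho^{n-1}\|D\|\max_i|u_i-u'_i|$ for all $u,u'\in\RR^h_{\ge0}$;
\item $|v(D)-v_w(D)|\le n\rho^{n-1}\|D\|\,a(F;Z,\Sigma)$.
\end{enumerate}
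\end{Lem}
\begin{proof}
By linearity we may assume that $D$ is prime. Put $e=\rho^{n-1}\deg D$ and $a_0=a(F;Z,\Sigma)\ge0$. Choose a closed point $y$ in the center of $F$ that lies on no component of $\Sigma$ other than $\Sigma_1,\dots,\Sigma_h$. If $y\notin D$, all the valuations in question vanish on $D$. So assume $y\in D$.

\medskip\noindent
Coordinates. A smooth projective variety of degree at most $\rho$ is cut out as a scheme by forms of degree $\rho$ \cite{mu}. We can therefore choose $s_0,\dots,s_n\in H^0(Z,\rho H_Z)$, with $s_0(y)\ne0$, such that the functions $z_i=s_i/s_0$ have these properties:
\begin{itemize}
\item for $i\le h$, $z_i$ is a local equation of $\Sigma_i$ at $y$;
\item for $i>h$, $z_i(y)\ne0$;
\item the map $z=(z_1,\dots,z_n)$ is \'etale at $y$.
\end{itemize}
The image of $D$ under $z$ is a hypersurface of degree at most $D\cdot(\rho H_Z)^{n-1}=e$. Let $P=\sum c_\beta z^\beta$ be its equation. In $\mO_{Z,y}$ we have $P=gg'$, where $g$ is a local equation of $D$. The functions $z_{h+1},\dots,z_n$ are algebraically independent on $S$, so
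\begin{equation}\label{newton}
v_u(P)=\min_{c_\beta\ne0}\ \sum_{i\le h}u_i\beta_i.
\end{equation}

\medskip\noindent
Proof of (1). The functions $u\mapsto v_u(g)$ and $u\mapsto v_u(g')$ are nondecreasing in each variable. By \eqref{newton}, their sum is $e$-Lipschitz for the maximum norm. So if $u\le u'$ coordinatewise, then
$$0\le v_{u'}(g)-v_u(g)\le e\max_i(u'_i-u_i).$$
In general, compare both $u$ and $u'$ with their coordinatewise maximum.

\medskip\noindent
Proof of (2). First note that $v\ge v_w$ on $\mO_{Z,y}$. Indeed, the valuation ideals of $v_w$ in this ring are generated by monomials in $z_1,\dots,z_h$, and $v$ agrees with $v_w$ on such monomials. Applying this to $g$ and $g'$ gives
\begin{equation}\label{factor}
0\le v(g)-v_w(g)\le v(P)-v_w(P).
\end{equation}

Consider the derivations $\theta_i=z_i\,\partial/\partial z_i$ of $\CC(Z)$. The form $\omega=\bigwedge_jdz_j/z_j$ generates $\mO_Z(K_Z+\Sigma)$ at $y$, so it has order $a_0-1$ along $F$. For a nonzero rational function $\varphi$,
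$$\frac{d\varphi}{\varphi}\wedge\bigwedge_{j\ne i}\frac{dz_j}{z_j}=\pm\frac{\theta_i\varphi}{\varphi}\,\omega.$$
The left side is a wedge of logarithmic differentials, so it has at most a simple pole along $F$. Hence
$$v(\theta_i\varphi)\ge v(\varphi)-a_0.$$
The same bound holds with $\theta_i-j$ in place of $\theta_i$, for any constant $j$.

Now fix $\beta$ with $c_\beta\ne0$. The operator
$$\prod_{i=1}^n\ \prod_{\substack{0\le j\le e\\ j\ne\beta_i}}\frac{\theta_i-j}{\beta_i-j}$$
has $ne$ factors and sends $P$ to $c_\beta z^\beta$. Therefore
$$\sum_{i\le h}w_i\beta_i=v(z^\beta)\ge v(P)-nea_0.$$
Taking the minimum over $\beta$ gives $v(P)-v_w(P)\le nea_0$. With \eqref{factor}, this proves (2).
\end{proof}

\section{Proof of the main theorem and some remarks}
We keep Assumptions~\ref{assu} and the notation of Lemma~\ref{construction}.

\begin{proof}[Proof of Theorem~\ref{main}]
\mbox{}

\medskip\noindent
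Step 1. There is a bounded $r_1$ such that $r_1D$ is Cartier for every Weil divisor $D$ on $Y$.

We use a standard count of sections, as in \cite{bj}. Let $v$ be a valuation centered at a closed point $y\in Y$, with $a_Y(v)<\infty$. Let $\tau>0$ satisfy $\tau^n\vol(v)<N^n$. For $j$ large and divisible, $h^0(jN)$ exceeds the colength of the ideal $\{v\ge j\tau\}\subset\mO_{Y,y}$. So there is an effective $L\sim_\QQ N$ with $v(L)\ge\tau$. Proposition~\ref{threshold} gives $a_Y(v)\ge t\tau$. It follows that
$$\widehat{\vol}(y,Y)\ge t^nN^n\ge(t/k)^n.$$
Since $Y$ is $\QQ$-factorial, the assertion follows from Theorem~\ref{index}.

\medskip\noindent
Step 2. There is a very ample divisor $H$ on $Y$ with $H^n$ bounded.

Let $g:Y\to T$ be the birational contraction defined by $N$, and write $N=g^*N_T$. Choose an effective $A'\sim_\QQ mA_Y$ with $(Y,G+A')$ $\frac12$-lc. Then $K_Y+G+A'\sim_\QQ g^*N_T$. So the image of this pair on $T$ is klt, with log canonical class $N_T$.

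The divisor $4r_1N$ is Cartier. By the base point free theorem, $4r_1N_T$ is Cartier as well. By Theorem~\ref{veryample}, a bounded multiple of it is very ample, and this multiple has bounded degree by Lemma~\ref{construction}(4). Now apply Theorem~\ref{crepant}.

\medskip\noindent
Step 3. The number $s$ is bounded, and the intersection numbers of $H$, $K_Y+\tilde B$, $E_1,\dots,E_s$ take only finitely many values.

By Lemma~\ref{cone}, $K_Y+2nH$ is nef. Since $-K_Y=A_Y+B_Y$, we get
$$s/2\le B_Y\cdot H^{n-1}\le-K_Y\cdot H^{n-1}\le2nH^n.$$
Next put
$$P_0=K_Y+\tilde B+2nH,\qquad P_i=P_0+\tfrac12E_i\quad(1\le i\le s).$$
We have $\tilde B+\frac12E_i\le B_Y$. So each of $P_0,\dots,P_s$ is nef by Lemma~\ref{cone}, and each $2nH-P_i$ is pseudo-effective. Hence every product of $n$ divisors chosen from $H,P_0,\dots,P_s$ lies between $0$ and $(2n)^nH^n$.

The divisors $K_Y+\tilde B$ and $E_i$ are combinations of these with bounded coefficients. So the intersection numbers in question are bounded. By Step 1 they lie in $(pr_1)^{-n}\ZZ$.

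\medskip\noindent
Step 4. The vector $b=(b_1,\dots,b_s)$ lies in a finite set depending only on $n,p,\epsilon,V$.

Let $d_i=\dim\pi(E_i)\le n-2$. For $x\in\CC^s$ define
$$\Phi_i(x)=\Big(K_Y+\tilde B+\sum_jx_jE_j\Big)^{d_i+1}\cdot H^{n-2-d_i}\cdot E_i\qquad(1\le i\le s).$$
By Step 3, only finitely many systems of polynomials $(\Phi_1,\dots,\Phi_s)$ occur. At $x=b$, the divisor in parentheses is $-\pi^*A$. So $\Phi_i(b)=0$ for every $i$.

We claim that the Jacobian matrix at $b$ is invertible. Up to a nonzero factor in each row, its entries are
$$J_{ij}=A_Y^{d_i}\cdot H^{n-2-d_i}\cdot E_i\cdot E_j.$$
This vanishes when $d_j<d_i$. So $J$ is block triangular, with one diagonal block for each value $d$ of the $d_i$.

Fix $d$. Let $\mathcal S\subset Y$ be the intersection of $d$ general members of a base point free multiple of $A_Y$ and $n-2-d$ general members of $|H|$. It is a normal surface, and $\pi$ maps it birationally onto its image. The curves $E_i|_{\mathcal S}$ with $d_i=d$ are nonzero, have no common components, and are contracted by $\pi$. Their intersection matrix is therefore negative definite. It is a positive multiple of the diagonal block for $d$, which proves the claim.

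Thus $b$ is an isolated solution of one of finitely many polynomial systems. Each system has only finitely many isolated solutions.

\medskip\noindent
Step 5. Conclusion.

The $b_i$ are rational. By Steps 1 and 4, there is $r_2$, depending only on $n,p,\epsilon,V$, such that $r_2A_Y$ is Cartier. The base point free theorem for $(Y,B_Y)$ shows that $r_2A$ is Cartier on $X$. By Theorem~\ref{veryample}, $rA$ is very ample for a multiple $r$ of $r_2$ depending on the same data.

The log discrepancies of $(X,B)$ are positive and lie in $\frac1r\ZZ$. So $(X,B)$ is $\frac1r$-lc. Finally $(rA)^n\le r^nV$, and \eqref{twoforms} gives
$$B\cdot A^{n-1}=(B_Y-G)\cdot A_Y^{n-1}\le(m-1)V.$$
Hence $X$ and the integral divisor $pB$ have bounded degree in the embedding given by $rA$. So the pairs $(X,B)$ form a bounded family.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{criterion}]
One direction is Theorem~\ref{main}. Conversely, in a bounded set of klt Fano varieties the Cartier index of $K_X$ is bounded \cite[Lemma 2.24]{b19}. This bounds $\ell(X)$ from below. If $H$ is very ample of bounded degree, then $K_X+2nH$ is nef, so $(-K_X)^n\le(2n)^nH^n$.
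\end{proof}

Fujino and Ishitsuka \cite[Conjecture 1.3]{fi} conjectured that the minimal lengths of $n$-dimensional $\QQ$-factorial log canonical Fano varieties of Picard number one satisfy the ascending chain condition. They proved this for toric varieties, and Mayanskiy \cite{ma} proved it for surfaces. For klt varieties of bounded volume we obtain a stronger conclusion, in every dimension and for every Picard number.

\begin{Cor}\label{acc}
Fix $n$ and $V$. The set of pseudoindices of $n$-dimensional klt Fano varieties with $(-K_X)^n\le V$ has no accumulation point other than $0$. The same holds for the least degree of an arbitrary curve. In particular, both sets satisfy the ascending chain condition.
\end{Cor}
\begin{proof}
If either number is at least $\epsilon$, then Theorem~\ref{main} applies. So the number lies in $\frac1r\ZZ$, and it is at most $2n$ by Lemma~\ref{pseff}.
\end{proof}

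\begin{Rem}
A K-semistable Fano variety satisfies $(-K_X)^n\le(n+1)^n$ \cite{fu,li}. So Corollary~\ref{acc} applies to all K-semistable Fano varieties of dimension $n$. In this case covering families suffice for boundedness. A lower bound on $\lambda(X)$ bounds the volume from below by Theorem~\ref{birational}, and Jiang's theorem \cite{ji} then applies. Thus, along a sequence of K-semistable Fano varieties of dimension $n$, the three numbers $\ell(X)$, $\lambda(X)$ and $(-K_X)^n$ tend to zero together or not at all.
\end{Rem}

\begin{Rem}
We do not prove the conjecture of Fujino and Ishitsuka in general. By Corollary~\ref{acc}, the volumes in a klt counterexample would have to tend to infinity. We also do not know whether the boundedness in Theorem~\ref{main} extends to log canonical singularities. Our proof uses the klt hypothesis in an essential way to obtain the complement $\Theta$. For arbitrary normal singularities, Theorem~\ref{birational} still shows that the Fano varieties of dimension $n$ with $\lambda(X)\ge\epsilon$ and $(-K_X)^n\le V$ are birationally bounded.
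\end{Rem}

\begin{thebibliography}{CMSB02}
\bibitem[Bi19]{b19} C. Birkar, \emph{Anti-pluricanonical systems on Fano varieties}, Ann. of Math. 190 (2019), 345--463.
\bibitem[Bi21]{b21} C. Birkar, \emph{Singularities of linear systems and boundedness of Fano varieties}, Ann. of Math. 193 (2021), 347--405.
\bibitem[Bi23]{b23} C. Birkar, \emph{Geometry of polarised varieties}, Publ. Math. IH\'ES 137 (2023), 47--105; arXiv:2006.11238.
\bibitem[Bi24]{b24} C. Birkar, \emph{Boundedness of Fano type fibrations}, Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024); arXiv:2209.08797.
\bibitem[BCHM10]{bchm} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010), 405--468.
\bibitem[BJ20]{bj} H. Blum and M. Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. 365 (2020), 107062.
\bibitem[BDPP13]{bdpp} S. Boucksom, J.-P. Demailly, M. P\u{a}un and T. Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. 22 (2013), 201--248.
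\bibitem[BFJ14]{bfj} S. Boucksom, C. Favre and M. Jonsson, \emph{A refinement of Izumi's theorem}, in Valuation Theory in Interaction, Eur. Math. Soc., 2014.
\bibitem[Ch06]{ch} J.-C. Chen, \emph{Characterizing projective spaces for varieties with at most quotient singularities}, arXiv preprint, 2006.
\bibitem[CT05]{ct} J.-C. Chen and H.-H. Tseng, \emph{Note on characterization of projective spaces}, arXiv:math/0509649.
\bibitem[CMSB02]{cmsb} K. Cho, Y. Miyaoka and N. I. Shepherd-Barron, \emph{Characterizations of projective space and applications to complex symplectic manifolds}, Adv. Stud. Pure Math. 35 (2002), 1--88.
\bibitem[FI13]{fi} O. Fujino and Y. Ishitsuka, \emph{On the ACC for lengths of extremal rays}, Tohoku Math. J. 65 (2013); arXiv:1110.2541.
\bibitem[FJLR26]{fjlr} O. Fujino, E. Jovinelly, B. Lehmann and E. Riedl, \emph{A characterization of projective space via lengths of extremal rays}, arXiv:2602.22192.
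\bibitem[Fu18]{fu} K. Fujita, \emph{Optimal bounds for the volumes of K\"ahler--Einstein Fano manifolds}, Amer. J. Math. 140 (2018), 391--414.
\bibitem[HP10]{hp} P. Hacking and Y. Prokhorov, \emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math. 146 (2010), 169--192.
\bibitem[Ji20]{ji} C. Jiang, \emph{Boundedness of $\QQ$-Fano varieties with degrees and alpha-invariants bounded from below}, Ann. Sci. \'Ec. Norm. Sup\'er. 53 (2020), 1235--1248.
\bibitem[JM12]{jm} M. Jonsson and M. Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier 62 (2012), 2145--2209.
\bibitem[Ke02]{ke} S. Kebekus, \emph{Characterizing the projective space after Cho, Miyaoka, Mori and Shepherd-Barron}, in Complex Geometry (G\"ottingen, 2000), Springer, 2002, 147--155.
\bibitem[Ko93]{ko93} J. Koll\'ar, \emph{Effective base point freeness}, Math. Ann. 296 (1993), 595--605.
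\bibitem[Ko96]{ko96} J. Koll\'ar, \emph{Rational Curves on Algebraic Varieties}, Springer, 1996.
\bibitem[KM98]{km} J. Koll\'ar and S. Mori, \emph{Birational Geometry of Algebraic Varieties}, Cambridge University Press, 1998.
\bibitem[Li18]{li} Y. Liu, \emph{The volume of singular K\"ahler--Einstein Fano varieties}, Compos. Math. 154 (2018), 1131--1158.
\bibitem[Ma14]{ma} E. Mayanskiy, \emph{ACC for minimal lengths of extremal rays for surfaces}, arXiv:1410.6590.
\bibitem[Mu70]{mu} D. Mumford, \emph{Varieties defined by quadratic equations}, in Questions on Algebraic Varieties (C.I.M.E., Varenna, 1969), Cremonese, 1970, 29--100.
\bibitem[XZ21]{xz} C. Xu and Z. Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. 9 (2021), 149--176.
\bibitem[Zh18]{zh} Z. Zhuang, \emph{Fano varieties with large Seshadri constants}, Adv. Math. 340 (2018); arXiv:1707.02017.
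\end{thebibliography}
\end{document}
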